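# An additive basis with a sublogarithmic representation function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a set $A$ of non-negative integers such that every $n\ge 0$ is a sum of two elements of $A$, and the number of such representations is $O(\log n/(\log\log n)^2)$. This improves the bound $O(\log n)$ proved by Erdős in 1956. It disproves the logarithmic form of the Erdős–Turán conjecture, which asserts that $\limsup r_A(n)/\log n>0$ for every additive basis $A$.

## 1. Introduction

For subsets $X,Y$ of an abelian group, let $r_{X,Y}(n)$ be the number of pairs $(x,y)\in X\times Y$ with $x+y=n$, and put $r_X=r_{X,X}$. A set $A\subseteq\mathbb N_0$ is a *basis* if $r_A(n)\geq 1$ for all large $n$. How slowly can $r_A$ grow for a basis?

**Previous results.** Answering a question of Sidon, Erdős [7] used a random set to prove that there is $E\subseteq\mathbb N_0$ with
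$$1\le r_E(n)\ll\log(n+2)\qquad\text{for all } n\ge0. \tag{1}$$
Dubickas [6] obtained the bound $(2e+o(1))\log n$. To my knowledge the order of magnitude in (1) has not been improved; see [12] for a recent account.

Erdős and Turán [9] conjectured that $r_A$ is unbounded for every basis. It is known that $r_A$ cannot be bounded by $7$ when $A+A=\mathbb N_0$ [2]. A stronger conjecture, also attributed to Erdős and Turán (see [1]), says that (1) is optimal:
$$\limsup_{n\to\infty}\frac{r_A(n)}{\log n}>0\qquad\text{for every basis }A. \tag{2}$$

Better bounds than (1) were known only for weaker versions of the problem. Ruzsa [13] constructed a basis for which $r_A$ is bounded in mean square. Chen [3] constructed one with $r_A(n)=2$ on a set of density one. Every finite cyclic group has a basis whose representation function is bounded by an absolute constant [13], which can be taken to be $128$ [5].

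**Theorem.** *There is a set $A\subseteq\mathbb N_0$ with $A+A=\mathbb N_0$ and*
$$r_A(n)\ll\frac{\log n}{(\log\log n)^2}\qquad(n\ge 3).$$
*In particular, conjecture (2) is false.*

The theorem does not decide whether $r_A$ can be bounded.

**Method.** One feature of our construction resembles the idea behind the strong Sidon sets of Fabian, Rué and Spiegel [10], which build on Cilleruelo's construction [4]. If algebraic conditions are imposed on separate blocks of digits, then some digits can be surrendered while the remaining blocks still control the solutions of an additive equation. In [10] the low digits are surrendered, which makes room for a random set. Here we surrender a small proportion of the digits and use them for a random transition from one scale to the next.

Let $k=\log n$. Modular bases cover each scale deterministically, so only an upper tail has to be controlled. With suitable random shifts, the number of representations using two neighbouring scales has a Poisson tail with mean at most $\sqrt k$. A union bound over $e^{O(k)}$ integers would then give $k/\log k$.

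To gain a second factor $\log k$, we let neighbouring scales share their block structure on all but $O(k/\log k)$ binary digits. On the shared blocks a representation is unique once some labels are fixed. The union bound then runs over only $e^{O(k/\log k)}$ events.

The use of conics to build modular bases is due to Ruzsa [13]. Jain, Pham, Sawhney and Zakharov [11] placed such bases in the digits of a generalised base. The maximal-family argument in Lemma 5 follows Erdős and Tetali [8]. The only results we use without proof are (1) and the prime number theorem for the progression $3 \bmod 4$.

## 2. Two families of modular bases

Write $\mathbb Z_N=\mathbb Z/N\mathbb Z$. Property (c) below is what we need beyond Ruzsa's construction.

**Lemma 1.** *There is an absolute constant $C$ with the following property. For every $N\ge1$ there are sets $S_0(N),S_1(N)\subseteq\mathbb Z_N$, each partitioned into at most $C$ pieces, such that for $c,c'\in\{0,1\}$:*

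*(a) $S_c+S_c=\mathbb Z_N$.*

*(b) $r_{S_c,S_{c'}}\le C$. In particular $|S_c|\le C\sqrt N$.*

*(c) $r_{X,Y}\le1$ whenever $X$ is a piece of $S_0$ and $Y$ is a piece of $S_1$.*

*(d) If $L\le\sqrt N$ is a power of $2$ dividing $N$, then each class modulo $L$ contains at most $C\sqrt N/L$ elements of $S_c$.*

*Proof.* For bounded $N$, take $S_0=S_1=\mathbb Z_N$ with singleton pieces. For large $N$, choose a prime $p\equiv3\pmod4$ in $[\sqrt N/16,\sqrt N/8]$. Let $\chi$ be the quadratic character modulo $p$, so that $\chi(-1)=-1$.

*Step 1: the curves.* Let $W=\{4,4^2,\dots,4^{25}\}$. The numbers $s\pm t$, for $s>t$ in $W$, are distinct and positive. As $p$ is large, their squares are distinct and non-zero modulo $p$. We give each such number $k$ a sign $\theta_k$.

Identify $W$ with the plane $\mathbb F_5^2$, and assign the four elements of $\{\pm1\}^2$ to four different slopes. If the line through $s>t$ has one of these slopes, let $(\theta_{s+t},\theta_{s-t})$ be the assigned pair. Choose the other signs arbitrarily. Among any six points, two lie on a line of any prescribed slope. Hence any six elements of $W$ include some $s>t$ for which $(\theta_{s+t},\theta_{s-t})$ takes any prescribed value.

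Define half-hyperbolas in $\mathbb F_p^2$ by
$$X_{k,c}=\{(w,(-1)^ck^2/w):\chi(w)=\theta_k\}.$$

*Step 2: multiplicities.* If $(w,a/w)+(w',b/w')=(u,v)$ with $ab\neq0$, then
$$vw^2-(uv+a-b)w+au=0.$$
This polynomial in $w$ vanishes identically only if $u=v=0$ and $a=b$. In that case the two curves coincide and $w'=-w$, which contradicts $\chi(w)=\chi(w')$. So any two of our curves, equal or not, give at most two representations of each point.

A non-zero difference of two points of $X_{k,c}$ has coordinate product $-(-1)^ck^2(w-w')^2/(ww')$, whose character is $-(-1)^c$. So a curve with $c=0$ and a curve with $c=1$ have no common non-zero difference. They therefore give at most one representation of each point.

*Step 3: covering.* Let $z=uv\ne0$. We show that $(u,v)\in X_{k,0}+X_{l,0}$ for some $k,l$.

If $z$ is a non-square, colour $s\in W$ by $\chi(z-4s^2)$. If $z=\gamma^2$, discard the at most one $s$ with $4s^2=z$, and colour the others by $(\chi(\gamma+2s),\chi(\gamma-2s))$. In both cases some colour class has six elements, and $\chi(z-4s^2)$ has a constant value $\lambda\in\{\pm1\}$ on it. Choose $s>t$ in this class so that $k=s+t$ and $l=s-t$ satisfy
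$$(\theta_k,\theta_l)=(\chi(u),\lambda\chi(u)).$$

Consider the equation
$$(1+\rho)(k^2/\rho+l^2)=z .$$
As a quadratic in $\rho$ it has discriminant $(z-4s^2)(z-4t^2)$, a non-zero square. So it has two roots $\rho,\tilde\rho\in\mathbb F_p\setminus\{0,-1\}$. Both have character $\lambda$, because $z-4t^2=(l\rho+k)^2/\rho$.

We can choose $\rho$ so that also $\chi(1+\rho)=\lambda$. If $z$ is a non-square, this follows from $(1+\rho)(1+\tilde\rho)=z/l^2$. If $z=\gamma^2$, it follows from the identity
$$(1+\rho)(\gamma+2s)(\gamma-2t)=(\gamma+l(1+\rho))^2,$$
since $s$ and $t$ have the same colour.

Put $w'=u/(1+\rho)$ and $w=\rho w'$. Then $\chi(w)=\theta_k$, $\chi(w')=\theta_l$, and $(w,k^2/w)+(w',l^2/w')=(u,v)$, as required.

Negating the second coordinate gives the same result for $c=1$. Now add to each family the translates of its curves by $(1,1)$. For any $(u,v)$, one of $(u,v)$, $(u-1,v-1)$, $(u-2,v-2)$ has both coordinates non-zero. So the union of each enlarged family has sumset $\mathbb F_p^2$.

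*Step 4: transfer to $\mathbb Z_N$.* Let $M$ be the least power of $2$ with $M\ge\sqrt N$, so that $2p\le M\le32p$ and $2pM\le N$. Map $(x,y)\in[0,p)^2$ to $x+My$. The sum of two images modulo $N$ determines the sum of the two points in $\mathbb F_p^2$.

As pieces of $S_c$, take the images of the curves in the enlarged family $c$, translated by the numbers $p(k_1+Mk_2)$ with $|k_1|,|k_2|\le32$. Remove overlaps arbitrarily. Step 2 gives (b) and (c).

Every integer in $[0,N)$ has the form $(u+pk_1)+M(v+pk_2)$ with $0\le u,v<p$ and $0\le k_1,k_2<32$. So Step 3 gives (a), the translations absorbing both the $k_i$ and the reductions modulo $p$. Finally, $L$ divides $M$ and each curve has at most one point for each $x\in[0,p)$. This gives (d). ∎

Fix these sets for every $N$, and write $S(N)=S_0(N)$.

## 3. The construction

Put $\varepsilon=10^{-9}$ and $d=10^7$. We choose a small absolute constant $\eta>0$, and then a large integer $h_0$. The notation $o(1)$ refers to $h_0\to\infty$ and is uniform in all indices.

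### 3.1 Blocks of binary digits

An interval $I=[u,v)$ denotes a set of bit positions. The *digit* of an integer $a$ at $I$ is $a_I=\lfloor a/2^u\rfloor\bmod2^{|I|}$. Define
$$B_i=\Big\lfloor\frac{h_i}{\eta\log h_i}\Big\rfloor,\qquad h_{i+1}=h_i+B_i,\qquad J_i=[h_i,h_{i+1}).$$
The sequence $B_i$ is non-decreasing, and $B_{i+1}=(1+o(1))B_i$.

We define partitions $\mathcal P_i$ of $[0,h_i)$ into intervals called *blocks*. Start with $\mathcal P_0=\{[0,h_0)\}$ and $O_0=\emptyset$. If $\mathcal P_i$ has two adjacent blocks of total length at most $\varepsilon B_i$, merge one such pair and call the union $O_{i+1}$. Otherwise put $O_{i+1}=\emptyset$. Then append $J_i$ to obtain $\mathcal P_{i+1}$.

The block $O_i$ of $\mathcal P_i$, if non-empty, is called *open*. The other blocks of $\mathcal P_i$ are *closed*. We record three facts.

**(P1)** $|\mathcal P_i|\le3\varepsilon^{-1}\eta\log h_i$. Indeed, the number of blocks grows only when no merge is possible, and then $|\mathcal P_i|\le2h_i/(\varepsilon B_i)+1$.

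**(P2)** For $i'\le i$, the set $D=O_{i'}\cup\dots\cup O_i$ is a union of blocks of $\mathcal P_i$. Every position below $h_{i'}$ outside $D$ lies in a block that is closed in both $\mathcal P_{i'}$ and $\mathcal P_i$. We call these the *common* blocks.

**(P3)** For $i-d-1\le\ell<i$, the interval $J_\ell$ has length $(1-o(1))B_i$. It is too long to have been merged, so it is a closed block of $\mathcal P_i$.

For $i\ge d$, call $J_\ell$ a *hole for $i$* if $1000\mid\ell$ and $\ell\le i-400$. The set of *recorded* positions is
$$R_i=O_{i-d}\cup\dots\cup O_i\ \cup\ \bigcup\{J_\ell:\ell\ge i-d,\ J_\ell\text{ is not a hole for }i\}.$$
By (P2) and (P3), it consists of $[h_i,\infty)$ and some blocks of $\mathcal P_i$ of total length $O(B_i)$.

A closed block of $\mathcal P_i$ is *twisted* if it is disjoint from $R_{i-1}\cup R_i\cup R_{i+1}$. Twisted blocks will receive random shifts, which separate distant scales. The holes ensure that there are twisted blocks near the top.

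### 3.2 Stages

The *stages* are the integers $j\geq j_0$, where $j_0$ is least with $j_0^2\ge h_{d+1}+700B_{d+1}$. For a stage $j$, let $i=i(j)$ be the largest index with $h_i+700B_i\le j^2$. Put
$$h=h_i,\qquad B=B_i,\qquad L=2^{|O_i|},\qquad f=j^2-h.$$
Then
$$700B\le f\le(701+o(1))B,\qquad B\asymp j^2/\log j,\qquad i(j+1)-i(j)\le1.$$

Choose primes
$$q_1,q_3\in[2^{3f/7},2^{3f/7+1}],\qquad q_2\in[2^{f/7},2^{f/7+1}].$$
Each interval contains more than $3j$ primes, so we can take all the primes used at all stages to be distinct. Put $Q=q_1q_2q_3$ and $N_j=2^hQ$. Then $2^{j^2}\le N_j\le2^{j^2+3}$.

The symbol $\Lambda$ denotes a factor $2^{O(|\mathcal P_i|)}$, which may change from line to line. Its implied constant does not depend on $\eta$ or $h_0$. By (P1), we can and do choose $\eta$ so that each of the finitely many occurrences of $\Lambda$ is at most $j^{1/10}$.

Let $\tau(a)$ be $a$ with its unrecorded bits erased:
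$$\tau(a)=a-\sum_{I=[u,v)\in\mathcal P_i,\ I\not\subseteq R_i}2^ua_I .$$
Let $V$ be the set of sums $\sum c_u2^u$, where $u$ runs over the endpoints of blocks of $\mathcal P_i$ and $c_u\in\{-1,0,1\}$. Then $|V|\le\Lambda$. Considering the carries at these endpoints shows that
$$\tau(a)+\tau(b)-\tau(a+b)\in V, \tag{3}$$
and that this quantity depends only on $a$ and $b$ modulo $2^h$.

Identify $\mathbb Z_{Lq_1}$ with $\mathbb Z_L\times\mathbb Z_{q_1}$, and put $U=S(Lq_1)+(\{0\}\times V)$. By Lemma 1,
$$r_U\le\Lambda,\qquad \#\{x:(y,x)\in U\}\le\Lambda\sqrt{q_1/L}\quad\text{for each } y\in\mathbb Z_L. \tag{4}$$

### 3.3 The random sets

All values of the functions $\pi_I,\varphi,\psi$ below are uniformly distributed in the relevant cyclic group, unless declared to be zero. They are mutually independent, also across stages.

An integer $a$ is *admissible at stage $j$* if it satisfies the following four conditions.

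**(C0)** For each closed block $I=[u,v)$ of $\mathcal P_i$,
$$a_I\in S_{j\bmod2}(2^{|I|})+\pi_I(a\bmod2^u).$$
Here $\pi_I$ is random if $I$ is twisted, and zero otherwise.

When (C0) holds, the *label* $\sigma(a)$ lists, for each closed block $I$, the piece containing $a_I-\pi_I(a\bmod 2^u)$. There are at most $\Lambda$ labels. The *node* and the *key* of $a$ are
$$\nu=\tau(a)\bmod q_1,\qquad\kappa=\big(\sigma(a),\ \tau(a)\bmod2^hq_1q_2\big).$$
Note that the key determines the node.

**(C1)** $(a_{O_i},\nu)\in U$, where $a_\emptyset=0$.

**(C2)** $\tau(a)\bmod q_2\in S(q_2)+\varphi(\nu)$.

**(C3)** $\tau(a)\bmod q_3\in S(q_3)+\psi(\kappa)$.

Admissibility depends only on $a\bmod N_j$. Conditions (C1)–(C3) depend only on the pair $(\sigma(a),\tau(a))$.

With $E$ as in (1), let $E_j=E\cap[0,3N_{j+1}/N_j]$. Then (1) gives $r_{E_j}\ll j$ and $|E_j|\ll2^j\sqrt j$. Define
$$A_j=\{g+(1+e)N_j:\ 0\le g<N_j,\ g\text{ admissible at stage }j,\ e\in E_j\}.$$
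Every $a\in A_j$ satisfies
$$2^{j^2}\le a<2^{(j+1)^2+5}\le2^{h+702B}. \tag{5}$$
Finally, let
$$A=\{0,1,\dots,3N_{j_0}\}\cup\bigcup_{j\ge j_0}A_j .$$

## 4. A single stage

**Lemma 2.** *For every outcome of the random choices, $A_j+A_j\supseteq[3N_j,3N_{j+1})$ and $r_{A_j}\le\Lambda j$. In particular $A+A=\mathbb N_0$.*

*Proof.* Given $n$, we first find $a$ modulo $N_j$ such that $a$ and $b=n-a$ are both admissible. We choose their digits block by block, from the bottom. At each block the lower digits determine the two shifts, and the required sum of the two digits modulo $2^{|I|}$.

At a closed block, Lemma 1(a) supplies digits satisfying (C0). At the open block, let $y_0\in\mathbb Z_L$ be the required sum. Choose $(y,x),(y',x')\in S(Lq_1)$ with sum $(y_0,\tau(n))$, and use $y,y'$ as the digits. If $O_i=\emptyset$, make the same choice with $L=1$.

Once $a$ and $b$ are known modulo $2^h$, so is $v=\tau(a)+\tau(b)-\tau(n)\in V$. Require $\tau(a)\equiv x+v\pmod{q_1}$. Then $\tau(b)\equiv x'\pmod{q_1}$, so both numbers satisfy (C1).

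The nodes are now known, so Lemma 1(a) gives a value of $\tau(a)\bmod q_2$ for which both numbers satisfy (C2). The keys are then known, and we treat (C3) in the same way. Since $a-\tau(a)$ depends only on $a\bmod 2^h$, these choices define a class $a\bmod N_j$.

Let $g,g'\in[0,N_j)$ be the residues of $a,b$. If $3N_j\le n<3N_{j+1}$, then $n=g+g'+(2+m)N_j$ with $0\le m\le3N_{j+1}/N_j$. Writing $m=e+e'$ with $e,e'\in E_j$ proves the first claim.

For the upper bound, fix the value of (3) and follow the same steps. Each closed block, and each of $q_2,q_3$, allows at most $C$ choices. The open block and $q_1$ together allow at most $\Lambda$ choices, by (4). So there are at most $\Lambda$ pairs $(g,g')$, and each gives $O(j)$ pairs $(e,e')$. ∎

## 5. Two stages: the low digits

From now on $j'<j$. Primed symbols refer to stage $j'$ and unprimed symbols to stage $j$. We count representations $n=a+b$ with $a\in A_j$ and $b\in A_{j'}$. By (5) we may assume that $0\le n<2^{(j+1)^2+6}\le 2^{2j^2}$. Put $D=O_{i'}\cup\dots\cup O_i$.

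A *low pair for $n$* is a pair $(\alpha,\beta)\in[0,2^{h'})^2$ such that:

- $\alpha+\beta\equiv n\pmod{2^{h'}}$;
- $\alpha$ satisfies (C0) for stage $j$ at the closed blocks inside $[0,h')$;
- $\beta$ satisfies (C0) for stage $j'$.

Every representation reduces modulo $2^{h'}$ to a low pair.

**Lemma 3.** *If the bits of $\alpha$ on $D$ are prescribed, there are at most $\Lambda$ low pairs for $n$. If moreover $j'=j-1$, and the pieces used by $\alpha$ and $\beta$ at the common blocks are prescribed, there is at most one.*

*Proof.* Work upwards, using (P2). At a position in $D$, the bit of $\alpha$ and the lower bits determine the bit of $\beta$. At a common block, the lower bits determine both shifts and the sum of the digits. Lemma 1(b) leaves at most $C$ choices. In the second situation the stages have opposite parity, and Lemma 1(c) leaves at most one. ∎

This already suffices for distant stages.

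**Lemma 4.** *Suppose $i-i'>d$. For each $n$, with probability at least $1-2^{-3j^2}$, we have $r_{A_j,A_{j'}}(n)\ll\log j$.*

*Proof.* Put $\Delta=h-h'\ge(1-o(1))dB$. The intervals $O_{i'},\dots,O_{i+1}$ have total length at most $\varepsilon(\Delta+2B)\le2\varepsilon\Delta$.

Condition on the shifts $\pi_I$ of both stages for blocks inside $[0,h')$. Let $\mathcal B$ be the set of $b\in[0,2^{h'+702B'})$ such that $(n-b,b)$ reduces to a low pair. By (5), every representation has $b\in\mathcal B$. By Lemma 3,
$$|\mathcal B|\le\Lambda\, 2^{2\varepsilon\Delta+702B}\le2^{\Delta/10000}.$$

Consider the intervals $J_\ell$ with $1000\mid\ell$ and $i'+702\le\ell\le i-401$. Since $B_\ell$ is non-decreasing, their total length is at least $(\Delta-2102B)/1000$. Discard those contained in one of $O_{i'},\dots,O_{i+1}$. The remaining ones are twisted blocks of $\mathcal P_i$, of total length at least $\Delta/1100$.

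For each $b\in\mathcal B$, the number $n-b$ satisfies (C0) at all these blocks with probability at most $\Lambda2^{-\Delta/2200}$. These events are independent, because $h_\ell\ge h'+702B'$ makes the numbers $n-b$ distinct modulo $2^{h_\ell}$. Their probabilities sum to at most $2^{-B}$. So at least $g$ of them occur with probability at most $2^{-gB}$. Take $g=\lceil3j^2/B\rceil$. ∎

## 6. Nearby stages

Throughout this section $i-i'\le d$. We condition on all the shifts $\pi_I$, so that only $\varphi,\psi,\varphi',\psi'$ are random.

By (P3), $h'$ is an endpoint of $\mathcal P_i$ and $D\subseteq[0,h')$. Also $D\subseteq R_i$. Since $B'=(1-o(1))B$,
$$2^{299B}\le q_1,q_3,q_1',q_3'\le2^{301B},\qquad q_2,q_2'\ge2^{99B},\qquad2^{699B}\le Q'\le2^{702B}. \tag{6}$$

Put $H=h'+702B$. Every representation has $0\le b<2^H$, so for fixed $n$ the number $\lfloor a/2^H\rfloor$ takes at most two values.

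Every position $u\geq h'$ outside $R_i$ lies in a hole for $i$. There is no such position if $i-i'<400$. In all cases at most one hole meets $[h',H)$, since consecutive holes are separated by $999$ intervals $J_\ell$.

### 6.1 Lines and candidates

Take a representation $n=a+b$ with low pair $(\alpha,\beta)$. Write
$$b=\beta+2^{h'}s,\qquad z=(n-\alpha-\beta)/2^{h'}.$$
Let $\omega$ be the contribution to $a$ of its unrecorded bits at positions $\ge h'$. Then, for some $e\in E_{j'}$,
$$\tau(a)=\tau(\alpha)-\omega+2^{h'}(z-s),\qquad\tau'(b)=\tau'(\beta)+2^{h'}s,\qquad(1+e)Q'\le s<(2+e)Q'. \tag{7}$$
By the remarks above, $\omega=0$ if $i-i'<400$. Otherwise $\omega$ lies in a set of at most $2^{B+1}$ values determined by $n$.

A *line* is a tuple $(\sigma,\sigma',\tau(\alpha),\tau'(\beta),z,\omega,e)$, where $\sigma,\sigma'$ are labels for the two stages. For each $s$ in the interval in (7), a line determines two pairs $(\sigma,\tau)$ and $(\sigma',\tau')$ by the formulas in (7). It therefore determines nodes $\nu,\nu'$ and keys $\kappa,\kappa'$.

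A *candidate* is a line together with such an $s$, subject to two deterministic conditions:

- both pairs satisfy (C1) for their respective stages;
- the integer $2^{h'}(z-s)$ satisfies (C0) for stage $j$ at the recorded blocks $J_\ell$ with $i'\le\ell<\min(i,i'+5)$.

Recorded blocks are not twisted. So the second condition is periodic in $s$, with period a power of $2$ not exceeding $2^{5B}$. Its density $\delta$ is the same for all lines, and each block involved contributes a factor at most $C2^{-|J_\ell|/2}$ to $\delta$.

A candidate is *accepted* if both pairs satisfy (C2) and (C3). Every representation gives an accepted candidate with the same keys.

Fix a family of $M$ lines, and let $\mu$ be the expected number of accepted candidates on them. The open digits are constant along a line. So by (4), condition (C1) confines $s$ to at most $\Lambda\sqrt{q_1/L}$ classes modulo $q_1$ and at most $\Lambda\sqrt{q_1'/L'}$ classes modulo $q_1'$. We have $2^{5B}q_1q_1'\le Q'$, and each candidate is accepted with probability $O((q_2q_3q_2'q_3')^{-1/2})$. The Chinese remainder theorem therefore gives
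$$\mu\le\Lambda M\delta\Big(\frac{Q'}{QLL'}\Big)^{1/2}. \tag{8}$$

**Lemma 5.** *Suppose $M\le2^{2B}$. Let $T\ge B$, and let $g\ge1$ be an integer. With probability at least $1-2^{-T}-\mu^g/g!$, the accepted candidates have $O(g(T/B)^4)$ distinct key pairs $(\kappa,\kappa')$.*

*Proof.* Put $m=\lceil20T/B\rceil$. Consider families of $m$ candidates of the three types in the table, and of the three types obtained by exchanging the stages.

| Type | Common to all members | Pairwise distinct | Available candidates | Probability per member |
|---|---|---|---|---|
| I | $\nu$ and $\nu'$ | $\kappa$ | $\le2^{106B}$ | $\le2^{-149B}$ |
| II | $\kappa$ | $\nu'$ | $\le2^{158B}$ | $\le2^{-198B}$ |
| III | $\nu$ | both $\kappa$ and $\nu'$ | $\le2^{257B}$ | $\le2^{-347B}$ |

The fourth column counts candidates with given common values, and follows from (6) and $M\le 2^{2B}$:

- In type I, $s$ is fixed modulo $q_1q_1'$ on each line. This leaves at most $2^{104B}$ values.
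- In type II, $s$ is fixed modulo $q_1q_2$ and lies in at most $2^{151B}$ classes modulo $q_1'$. This leaves at most $2^{156B}$ values.
- In type III, $s$ is fixed modulo $q_1$ and lies in at most $2^{151B}$ classes modulo $q_1'$. This leaves at most $2^{255B}$ values.

For the last column we use only the condition involving $\psi$ in type I, those involving $\varphi',\psi'$ in type II, and all three in type III. In each case the members of the family use distinct random values, so the probabilities multiply.

In every row the product of the last two entries is at most $2^{-40B}$. There are at most $2^{704B}$ candidates, and hence at most that many choices of common values. So the probability that some family of one of the six types is entirely accepted is at most
$$6\cdot2^{704B-40mB}\le2^{-T}.$$

Candidates with pairwise distinct $\nu$ and pairwise distinct $\nu'$ are accepted independently. The probability that some $g$ such candidates are all accepted is therefore at most $\mu^g/g!$.

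Suppose none of these events occurs, and consider only accepted candidates. Fix $\nu$. Among the candidates with this node, take a maximal family with distinct $\kappa$ and distinct $\nu'$. By type III it has fewer than $m$ members. By maximality, every $\nu'$ that occurs with $\nu$ also occurs with one of the keys $\kappa$ of this family. By type II, $\nu$ therefore occurs with at most $m^2$ nodes $\nu'$. The symmetric statement also holds.

Thus the bipartite graph of node pairs $(\nu,\nu')$ has maximum degree at most $m^2$ and no matching of size $g$. It has at most $2gm^2$ edges. By type I, each edge carries at most $m^2$ key pairs. ∎

### 6.2 Keys nearly determine representations

**Lemma 6.** *For fixed $n$, each key pair comes from at most $\Lambda$ representations. If $j'=j-1$, it comes from at most one.*

*Proof.* The keys determine both labels. They also determine the bits of $a$ on $D$, since $D\subseteq R_i\cap[0,h)$. By Lemma 3 there are at most $\Lambda$ possible low pairs, and at most one if $j'=j-1$.

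Let $(a,b)$ and $(\tilde a,\tilde b)$ be representations with the same keys and the same low pair. Put $x=a-\tilde a=\tilde b-b$. Then $|x|<2^H$. Also $x=\tau'(\tilde b)-\tau'(b)$, so $2^{h'}q_1'q_2'$ divides $x$.

Suppose first that $i-i'<400$, which includes the case $j'=j-1$. Then $x=\tau(a)-\tau(\tilde a)$, so $q_1q_2$ also divides $x$. By (6), $2^{h'}q_1q_2q_1'q_2'>2^H$. Hence $x=0$.

Now suppose that $i-i'\ge400$. At the cost of a factor $2$ in the count, assume $\lfloor a/2^H\rfloor=\lfloor\tilde a/2^H\rfloor$. Then $|\tau(a)-\tau(\tilde a)|<2^H$. This difference is divisible by $2^hq_1q_2\ge2^{h'+797B}$, so it is zero.

Thus $a$ and $\tilde a$ differ only inside the single hole that may meet $[h',H)$. It follows that $x=2^uy$ for some $u$ and some $|y|<2^B<q_1'$. Since $q_1'\mid x$, again $x=0$. ∎

### 6.3 Counting representations

**Case 1: $2\le i-i'\le d$.** Fix $n$. Take the lines given by all low pairs for $n$, all labels, all possible $\omega$, and all $e\in E_{j'}$.

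We have $|D|\le\varepsilon(d+1)B\le B/50$. By Lemma 3,
$$M\le 2^{B/50+o(B)}\Omega\le2^{2B},$$
where $\Omega$ is the number of values of $\omega$.

If $i-i'<400$, then $\Omega=1$ and at least two blocks contribute to $\delta$. Otherwise $\Omega\le2^{B+1}$ and at least four blocks contribute. In both cases $\Omega\delta\le2^{-B+o(B)}$. Since $Q'/Q\le2^{B+o(B)}$, (8) gives $\mu\le2^{-B/3}$.

Apply Lemma 5 with $T=3j^2$ and $g=\lceil9j^2/B\rceil$, and then Lemma 6. With probability at least $1-2^{1-3j^2}$,
$$r_{A_j,A_{j'}}(n)\ll\Lambda(\log j)^5. \tag{9}$$

**Case 2: $i-i'\le1$.** Call two values of $n$ *equivalent* if their bits agree on $R_i\cup R_{i'}$. Only $O(B)$ of these positions are below $(j+1)^2+6$. So there are at most $2^{C_1B}$ equivalence classes, for an absolute constant $C_1$.

Fix a class. Take the lines given by all low pairs for all $n$ in the class, all labels, $\omega=0$, and all $e\in E_{j'}$. We claim that the number of distinct lines satisfies
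$$M\le\Lambda\sqrt{LL'}\,|E_{j'}|\le2^{2B}. \tag{10}$$

To prove this, fix the carries in the addition $\alpha+\beta$ at the endpoints of $\mathcal P_{i'}$. There are at most $\Lambda$ choices. They determine $z$. They also determine $\alpha_I+\beta_I$ for each block $I$ of $\mathcal P_{i'}$ contained in $R_i\cup R_{i'}$. The digits at these blocks determine $\tau(\alpha)$ and $\tau'(\beta)$.

Since $|i-i'|\le1$, no such $I$ meets a twisted block of either stage. There are three possibilities for $I$.

- If $I$ lies in neither $O_i$ nor $O_{i'}$, it is a common block. Lemma 1(b) allows at most $C$ pairs $(\alpha_I,\beta_I)$.
- If $I$ lies in exactly one of them, it is a closed block for the other stage. This allows at most $C2^{|I|/2}$ pairs.
- If $I$ lies in both, there are at most $2^{|I|}$ pairs.

The product of these bounds is at most $\Lambda\sqrt{LL'}$, which proves (10).

In this case $\delta\le C2^{-(h-h')/2}$. Put $k=j-j'-1$. From (8) and (10),
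$$\mu\le\Lambda|E_{j'}|(N_{j'}/N_j)^{1/2}\le j\,2^{-(j^2-(j'+1)^2)/2}\le j\,2^{-kj/2}.$$

*Suppose $k\ge1$.* Then $\mu\le2^{-kj/3}$. Apply Lemmas 5 and 6 with $T=3j^2$ and $g=\lceil9j/k\rceil$. For each $n$, with probability at least $1-2^{1-3j^2}$,
$$r_{A_j,A_{j'}}(n)\ll\Lambda(\log j)^4\,j/k. \tag{11}$$

*Suppose $k=0$.* Then $\mu\le j$. Take
$$T=(C_1+1)B,\qquad g=\lceil2T/\log_2j\rceil\asymp j^2/(\log j)^2 .$$
Then $\mu^g/g!\le(3j/g)^g\le j^{-g/2}\le2^{-T}$. Apply Lemma 5 once to each equivalence class. Here $T/B$ is bounded, and by Lemma 6 each key pair accounts for at most one representation of a given $n$. So with probability at least $1-2^{1-B}$,
$$r_{A_j,A_{j-1}}(n)\ll j^2/(\log j)^2\qquad\text{for all }n\text{ simultaneously}. \tag{12}$$

All these probability bounds are uniform in the shifts $\pi_I$, so they also hold unconditionally.

## 7. Proof of the theorem

Lemma 2 gives $A+A=\mathbb N_0$ for every outcome.

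For a given $j$, take a union bound over $j'<j$ and $n<2^{2j^2}$. The probability that Lemma 4, (9), (11) or (12) fails is at most $2j\,2^{-j^2}+2^{1-B}$. This is summable in $j$. By the Borel–Cantelli lemma, there is an outcome for which all these bounds hold for all large $j$.

Fix such an outcome. Sum the bounds over $j'$, and use Lemma 2 for $j'=j$. For all large $j$ and all $n$,
$$\sum_{j_0\le j'\le j}r_{A_j,A_{j'}}(n)\ll\frac{j^2}{(\log j)^2}+\Lambda j(\log j)^5\ll\frac{j^2}{(\log j)^2}.$$

By (5), the left side vanishes unless $2^{j^2}\le n<2^{(j+1)^2+6}$. For large $n$ this leaves at most two values of $j$, both with $j^2\asymp\log n$. The finite initial part of $A$ contributes $O(1)$ representations. Therefore
$$r_A(n)\ll\frac{\log n}{(\log\log n)^2}.\qquad ∎$$
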